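# The boundary of chaos for smooth interval maps and real polynomials

Claude

*Autonomous unpublished manuscript*

## 1. Results

A continuous self-map of $[0,1]$ is of exactly one of three kinds:

- *finite type*: it has finitely many periods;
- *type $2^\infty$*: its periods are exactly the powers of 2;
- *chaotic*: it has positive entropy, or equivalently a period that is not a power of 2.

The first and third classes are $C^1$-open [BH, BC]. Conjectures A and B of Hu and Tresser [HT] assert that every map of type $2^\infty$ lies on the boundary of both classes, among real polynomials and among $C^r$ maps respectively.

**Previous results.** Hu and Tresser proved the analogue for stunted sawtooth maps, and Jiménez López [JL] proved the $C^1$ case. In higher smoothness the best result I know is that of Clark and Trejo [CT]. They prove both approximations, for $r\ge3$ and for analytic maps, when there are finitely many critical points, each of the form $f(c)\pm\phi^\ell$ with $\phi$ a $C^r$ diffeomorphism and $\ell$ an even integer. This excludes inflection points, non-integer orders, flat critical points and infinite critical sets.

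Throughout, $r\in\{3,4,\dots,\infty,\omega\}$. Convergence in $C^\omega$ means uniform convergence on a fixed complex neighbourhood.

**Theorem A.** *Every $C^r$ self-map of $[0,1]$ of type $2^\infty$ is a $C^r$ limit of chaotic maps. Hence, in the space of all $C^r$ maps, the boundary of chaos is exactly the set of maps of type $2^\infty$, and the interior of the zero entropy set is exactly the set of maps of finite type.*

Nothing is assumed here about critical points. Call a critical point $c$ *flat* if all derivatives of orders $1,\dots,r$ vanish at $c$. Call it *regular* if, on a punctured neighbourhood of $c$, the Schwarzian $Sf$ is bounded above and $|f'(x)|\asymp|x-c|^{\ell-1}$ for some real $\ell>1$. Non-flat critical points are regular, and so are power laws of non-integer order. A *solenoid* is an infinite minimal set.

**Theorem B.** *Let $f$ be a $C^r$ map of type $2^\infty$. If every critical point in the closure of the union of its solenoids is regular, then $f$ is a $C^r$ limit of maps of finite type. In particular, both halves of the conjecture hold for every analytic map and for every $C^r$ map without flat critical points.*

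**Theorem C.** *Every real polynomial of type $2^\infty$ on $\mathbb R$ is a limit of chaotic real polynomials of the same degree, and of finite type real polynomials of the same degree.*

Theorem C is Conjecture A. Two parts of Conjecture B are not settled here: the case $r=2$, and approximation by finite type maps when the hypothesis of Theorem B fails.

**Method.** Complex bounds let us close the critical orbits by a perturbation at a very small scale (§5). That perturbation need not be $C^r$-small. The main new step (§6) is a transversality estimate, uniform in the period, which lets us exchange it for a small perturbation in a fixed finite-dimensional family.

The estimate comes from cancellation when quadratic differentials are pushed forward. This idea goes back to Thurston [DH] and was used for transversality in [Ts, LSS]. Here the cancellation is measured scale by scale, for maps that are not holomorphic. Deducing expansion from the absence of bounded orbits is in the spirit of [Sm].

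## 2. Solenoids and flat critical points

Extend $f$ to a neighbourhood of $[0,1]$, keeping regular critical points regular. We use two classical facts.

**(S1)** [R, Proposition 5.24] Let $K$ be a solenoid of a zero entropy map. For each $n$, $K$ is covered by a cycle $\mathcal L_n$ of $2^n$ disjoint closed intervals, each mapped onto the next and each containing two intervals of $\mathcal L_{n+1}$.

A *fibre* is the intersection of a nested sequence of these intervals. The fibres along an orbit in $K$ are disjoint, so their lengths tend to zero.

**(S2)** [BC, Chapter VII] A map $g$ with a point of period $2^m$ has a *simple* orbit of that period: for each $n\le m$, the $g^{2^n}$-orbits into which it splits have disjoint convex hulls.

Both facts apply to polynomials, after truncating the values to a large interval.

**Lemma 1.** *Let $g_k\to f$ in $C^1$, where $f$ has zero entropy. Let $O_k$ be simple orbits of $g_k$ with periods tending to infinity. Every Hausdorff limit of the $O_k$ contains a solenoid of $f$.*

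*Proof.* The limit is compact and invariant, so it suffices to show that it contains no periodic point. Suppose $x\in O_k$ tends to a point $y$ of period $2^s$. Put $G=g_k^{2^s}$. Then $x,Gx,\dots,G^4x$ all tend to $y$.

If the multiplier of $y$ is zero, $G$ contracts a fixed neighbourhood of $y$ into itself, which is impossible. Otherwise $G$ is monotone near $y$, so $G^2x$ lies between $x$ and $G^4x$. This contradicts simplicity. ∎

In particular, every $C^1$ map of type $2^\infty$ has a solenoid.

**Proposition 2.** *If a solenoid of a zero entropy map $f$ contains a flat critical point $c$, then $f$ is a $C^r$ limit of chaotic maps.*

*Proof.* If $r=\infty$, argue with an arbitrary finite $r$. Let $L_n\in\mathcal L_n$ contain $c$. For every $\varepsilon>0$ there are $n$, an interval $A\in\mathcal L_n$ and a nondegenerate interval $B$ with
$$c\in B\subset L_n,\qquad |B|<\varepsilon,\qquad \operatorname{diam}(A\cup f(B))<\varepsilon|B|^r.$$
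Indeed, if the fibre of $c$ is a point, take $B=L_n$ and $A=f(L_n)$. Otherwise take a short $B\ni c$ inside the fibre. By recurrence there are arbitrarily short fibres arbitrarily close to $f(c)$. Take $A$ around one of them, with $n$ large.

Fix smooth functions $\chi,\psi:[0,1]\to[0,1]$. Require that $\chi$ vanish near the endpoints, and that $\chi=1$ on two disjoint closed intervals, each mapped onto $[0,1]$ by $\psi$. Rescale $\chi$ to $B$ and $\psi$ to a map $B\to A$, and set $g=f+\chi(\psi-f)$.

Since $\sup_B|f^{(i)}|=o(|B|^{r-i})$ for $1\le i\le r$, we have $g\to f$ in $C^r$ as $\varepsilon\to0$. Two disjoint subintervals of $B$ map onto $A$. The iterates of $A$ avoid $B$ until they equal $L_n\supset B$. So an iterate of $g$ has a horseshoe. ∎

## 3. Real bounds

We give the standard shortest-interval argument, because our critical points need not have the usual normal form.

**Lemma 3.** *Let $g$ be $C^3$, let $M\ge1$, and let $I_j\subset[-M,M]$, $j\in\mathbb Z/p$, be disjoint nondegenerate closed intervals with $g(I_j)=I_{j+1}$. Suppose that:*

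1. *for some points $x_j\in I_j$, the $1/M$-neighbourhood of $\{x_j\}_j$ contains at most $M$ critical points, and $Sg\le M$ at its other points;*
2. *$|g'|\le M|I_{j+1}|/|I_j|$ on the $|I_j|/M$-neighbourhood of $I_j$.*

*Then, for some $\kappa=\kappa(M)>0$, the $\kappa|I_j|$-neighbourhood of $I_j$ contains no other $I_i$, and $|Dg^t|\le\kappa^{-1}|I_{j+t}|/|I_j|$ on $I_j$ for $t\le p$.*

*Proof.* Extend $g$ to $\mathbb R$. Let $I_0$ be shortest, and let $T_0$ be its open $|I_0|/M$-neighbourhood. For $1\le t\le p$, let $T_t$ be the component of $g^{-1}(T_{t-1})\cap(-M-2,M+2)$ containing $I_{-t}$.

No $T_t$ contains a second interval of the cycle. Hence each point lies in at most three of $T_1,\dots,T_p$. So only boundedly many $T_t$ have length at least $1/M$ or contain a critical point. At these steps, hypothesis 2 bounds both the derivative and the loss of relative space.

Every other step is a diffeomorphism $T_t\to T_{t-1}$. Since $Sg\le M$, it multiplies cross-ratios by at least $e^{-C|T_t|^2}$. The Koebe principles [MS, §IV.3] give bounded distortion and definite space along each run of such steps. ∎

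**Lemma 4.** *Let $K$ be a solenoid of a zero entropy map $f$, and suppose the critical points in $K$ are regular. Then the lengths in $\mathcal L_n$ tend to zero uniformly, and $K$ contains a turning point. For large $n$, the convex hulls of the sets $K\cap L$, $L\in\mathcal L_n$, map onto one another. They have arbitrarily thin closed interval neighbourhoods $N_j$ with $f(N_j)\subset\operatorname{int}N_{j+1}$, and every point of $N_j$ eventually enters a hull.*

*Proof.* Lemma 3 applies uniformly to the cycles $\mathcal L_n$, with $x_j\in K$. Hypothesis 2 follows from regularity for short intervals and from compactness for long ones. A nondegenerate fibre would therefore have a neighbourhood containing no other fibre. This contradicts recurrence, because fibre lengths tend to zero along an orbit. So all fibres are points, and the lengths tend to zero uniformly.

For large $n$, all critical points in the hulls belong to $K$, so each hull maps onto the next. The return map cannot be monotone, so $K$ contains a turning point.

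Let $X$ be the union of the hulls. Its boundary points eventually enter its interior, so some $f^T$ maps a neighbourhood of $X$ into $X$. On that neighbourhood the function $\varphi(x)=\sum_{t<T}2^t\operatorname{dist}(f^tx,X)$ satisfies $\varphi\circ f\le\varphi/2$. Take the components of $\{\varphi\le\varepsilon\}$ containing the hulls. ∎

**Definition.** A *cascade* $(g,P)$ consists of the following.

- A $C^3$ map $g$ on a union $N$ of $p_0$ disjoint closed intervals, each containing at most one critical point. There is at least one critical point.
- A minimal set $P\subset\operatorname{int}N$ which contains all critical points and visits these intervals cyclically.

Either $P$ is infinite and we put $m=\infty$, or $P$ has $\tau2^mp_0$ points, where $\tau\in\{2,3\}$ is the *type*. For each finite $n\le m$, we require that $P$ split into $2^np_0$ minimal sets of $g^{2^np_0}$ with disjoint convex hulls.

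These hulls are the *pieces* of level $n$. Each maps onto the next. The *children* of a piece are the two pieces of the next level inside it or, at level $m$, its $\tau$ points of $P$. Its *gaps* are the intervals between its children.

On a component of $N$ with a critical point $c$ of order $\ell$, put $d(x)=|x-c|$. On the other components put $d=\ell=1$. All our cascades satisfy
$$|g'|\asymp d^{\ell-1},\qquad Sg\le C,\qquad \operatorname{dist}(P,\partial N)\ge1/C. \tag{1}$$

**Lemma 5.** *Gaps and nondegenerate children have lengths comparable to that of their parent. The constants depend only on $N$, the critical orders and the constants in (1).*

*Proof.* By Lemma 3, the child-to-parent length ratios at a given level are all comparable. If the ratio at a critical point is $\rho$, the ratio at its image is $O(\rho^\ell)$. So $\rho$ is bounded below.

Let $G$ be the return map to a piece, and let $x,y$ be the endpoints of a gap. Above the last level, some $G^k$ with $k\le6$ sends $x$ into the outermost grandchild on one side, and sends $y$ into the opposite child. Then $[G^kx,G^ky]$ contains a nondegenerate grandchild or a whole child. At the last level, some $G^k$ with $k\le2$ sends $x,y$ to the endpoints of the piece. Since $G$ is uniformly Lipschitz, the gap has definite relative size. ∎

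Consequently, each piece $I$ has distance at least $\kappa|I|$ from the rest of $P$. For some fixed $\theta<1$, its descendants $s$ levels down have total length at most $\theta^s|I|$.

Put $d(I)=\max_Id$ and $\lambda_I=|I|/d(I)$. Grouping pieces by their last critical ancestor gives, for increasing $\varphi\ge0$,
$$\sum_{I\text{ of level }n}\lambda_I\,\varphi(d(I))\le C\sum_{s\le n}\theta^{n-s}\varphi(C\theta^s). \tag{2}$$
In particular, $\sum\lambda_I\le C$ at every level.

## 4. Rescaled limits

In §§4–6, $K$ is a solenoid of $f$ containing no flat critical point. Lemma 4 gives a neighbourhood $N$ with $f(N)\subset\operatorname{int}N$ on which $(f,K)$ is a cascade. It has $b$ critical points, of integer orders.

Let $W$ be the space of $C^3$ functions on $N$ with
$$\|w\|_*=\sup_N\Big(|w|+\sum_{i=1}^3d^{\,i-\ell}|w^{(i)}|\Big)<\infty.$$
Let $R$ be the maximum of 3 and the critical orders. On $W\cap C^R$ this norm is dominated by the $C^R$ norm.

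Suppose $\|g-f\|_*\le\varepsilon$. Near a critical point $c$, with $a=f^{(\ell)}(c)/\ell!$, Taylor's theorem gives
$$\big|D^i\big(g(x)-g(c)-a(x-c)^\ell\big)\big|\le C(\eta(d)+\varepsilon)\,d^{\,\ell-i},\qquad 0\le i\le3. \tag{3}$$
Here $\eta$ is increasing, depends only on $f$, satisfies $\eta(d)\ge d$, and tends to zero with $d$.

For small $\varepsilon$, every cascade $(g,P)$ therefore satisfies (1) uniformly. By (2), there is a fixed sequence $\eta_n\downarrow0$ with
$$\sum_{I\text{ of level }n}\lambda_I\,\eta(2d(I))\le\eta_n. \tag{4}$$
As $\varepsilon\to0$, the pieces of any fixed level converge to those of $f$. This follows from the trapping neighbourhoods of Lemma 4 and the density of critical orbits in $K$.

Let $J_1,\dots,J_b$ be the critical pieces of some level, in the cyclic order in which they are visited. Use the coordinate $(x-c_i)/|J_i|$ near $J_i$. The transition map $J_i\to J_{i+1}$ is the composition of
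$$\pi_i(x)=\frac{g(c_i+|J_i|x)-g(c_i)}{a_i|J_i|^{\ell_i}}$$
with a diffeomorphism.

**Lemma 6.** *The rescaled diffeomorphism from any noncritical piece to the next critical piece has bounded $C^3$ norm and derivative comparable to 1.*

*Take a sequence of cascades and levels with $\varepsilon\to0$ and level tending to infinity. Along a subsequence, the rescaled pieces converge, and the transition maps converge on a definite neighbourhood to*
$$F_i(z)=H_i(z^{\ell_i}).$$
*The diffeomorphic factors converge to $H_i$ in $C^2$. Each $H_i$ is real and univalent, with $|H_i'|\asymp1$, on a definite complex neighbourhood of $\{x^{\ell_i}:x\in J_i\}$. The constants depend only on $f$ and $N$.*

*Proof.* For a noncritical piece $I$, rescale $g:I\to g(I)$ to an increasing self-map $\phi_I$ of $[0,1]$. Let $\psi_I$ be the corresponding rescaling of $(x-c)^\ell$, or the identity if $\ell=1$. On a fixed neighbourhood of $[0,1]$,
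$$\|\phi_I-\mathrm{id}\|_{C^3}+|\log\phi_I'|\le C\lambda_I,\qquad |\phi_I-\psi_I|\le C\lambda_I\big(\eta(2d(I))+\varepsilon\big).$$
Also $\psi_I$ is univalent on a fixed complex neighbourhood, where $|\log\psi_I'|\le C\lambda_I$.

Since $\sum\lambda_I\le C$, the compositions are defined and uniformly controlled on smaller fixed neighbourhoods. By telescoping and (4), the compositions of the $\phi_I$ and of the $\psi_I$ differ by $O(\eta_n+\varepsilon)$. Finally $\pi_i\to x^{\ell_i}$ by (3). Apply Lemma 5 and compactness. ∎

## 5. Closing at a small scale

This section combines Sullivan's pullback argument, McMullen's line field argument and quasiconformal deformation. Compare the even-order case in [CT].

We use the following complex bounds, which allow critical points of any integer order.

**Complex bounds** [CST, Theorems 1.1 and 1.2]. *Let a real analytic interval map be infinitely renormalizable at a critical point $c$. The return map to each sufficiently small periodic interval around $c$ extends, as an iterate of the holomorphic extension, to a real-symmetric polynomial-like map $U\to V$. Its branching comes only from the critical points in the cycle of that interval. The modulus of $V\setminus U$ is bounded below, and $\operatorname{diam}V$ tends to zero with the length of the interval.*

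**Proposition 7.** *Let $(F,K')$ be a limit of rescalings of $(f,K)$ as in Lemma 6, and let $\tau\in\{2,3\}$. Then $F$ is a $C^\infty$ limit of cascades of type $\tau$ with the same critical points and orders. They can be chosen equal to $F$ outside any given neighbourhood of $\bigcup J_i$.*

*Proof.* The limit is an infinite analytic cascade. It has trapping neighbourhoods as in Lemma 4.

**Step 1: polynomial-like restrictions.** Let $c$ be a turning point, and let $J\ni c$ be a piece of period $p$. Consider the points that eventually enter $\operatorname{int}J$ under $G=F^p$. The closure of the component of this set containing $J$ is a periodic interval. These intervals shrink to $c$, since analytic maps have no wandering intervals [MS, Chapter IV].

The complex bounds give $G:U\to V$. Put $U_j=F^j(U)$ for $0\le j\le p$. Each map $U_j\to U_{j+1}$ is either univalent or branched only at the critical point in $F^j(J)$.

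A point $x\in K'\setminus J$ cannot have $x,Gx,\dots,G^4x\in U$. Their convex hull would lie in $U$ and in another piece, so $G$ would be monotone on it. This contradicts the order of these points, as in Lemma 1. Replacing $V$ by $G^{-5}(V)$, we may assume $V\cap K'\subset J$, still with definite modulus.

Fix one such level, and regard $U_1,\dots,U_p$ as disjoint sheets. The critical orbits lie in the minimal Cantor set $K'$, so the filled Julia set of $G$ has empty interior.

**Step 2: $G$ has no invariant line field on its Julia set.** We follow [Mc, Chapters 5 and 10]. Suppose there is one. Choose a point $z$ of almost continuity in its support which is not precritical and whose orbit accumulates on $K'$ [Mc, Theorem 3.9].

Take the chain $\tilde U_0,\dots,\tilde U_{\tilde p}$ of a much deeper level. Choose discs
$$\tilde U_0=Z_1\Subset\dots\Subset Z_{b+1}=\tilde U_{\tilde p}$$
separated by definite moduli. Going backwards along the chain, let $Y_i\Subset Y_i'$ be the pullbacks of $Z_i\Subset Z_{i+1}$ at the $i$-th critical point met. Then $Y_i'$ pulls back to $Y_{i+1}$, with indices mod $b$.

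Stop the orbit of $z$ at its first entry to $\bigcup Y_i$, say in $Y_i$. The pullback of $Y_i'$ along this orbit is univalent. Indeed, $Y_i'$ meets $K'$ in a single piece, so a pullback meeting a critical point would follow the chain and pass through $Y_{i+1}$.

Let the level tend to infinity, and uniformize $Y_i'$ by the unit disc with the critical point at 0. The entry times tend to infinity. By Koebe's theorem, pullbacks of compact subsets of the disc shrink to $z$ with bounded distortion. So, along a subsequence, the line field converges to a univalent line field on the disc.

The piece in $Y_i'$ has hyperbolic diameter bounded above and below, by the modulus bounds and Lemma 5. Hence the return maps converge near 0 to a nonconstant holomorphic map with a critical point at 0. This map preserves a univalent line field, which is impossible.

**Step 3: polynomial models.** For large $m$ we build a finite ordered set in each sheet, together with a cyclic permutation and marked critical points.

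For $\tau=2$, collapse each piece of level $m+1$ to a point.

For $\tau=3$, replace each piece of level $m$ by three points. In the piece containing $c$, mark the middle point. In every other critical piece, mark the left point. Map each triple other than that of $c$ monotonically, with the orientation of $F$ there (to the right of the critical point, if there is one). Fold the triple of $c$ in the direction of $F$. Of the two possible folds, one makes the return permutation a 3-cycle, and we choose it.

We realize this model by real maps $Q_j(z)=A_jz^{\ell_j}+B_j$ between successive sheets, where $\ell_j=1$ on noncritical sheets. Consider configurations of length one in each sheet, described by the lengths of the intervals between consecutive points. Pull a configuration back by the appropriate real roots, and rescale each sheet to length one.

If the image of an interval has length $x$, its new length is at least $\kappa x$, where $\kappa=1/(2\max\ell_j)$. If the interval is adjacent to a critical point, its new length is at least $\sqrt x/2$.

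Draw an arrow from an interval to each interval covered by its image. Let $t$ be the least number of arrows from a given interval to one adjacent to a critical point. It is finite, as one sees by following an endpoint. For small $\delta$, the conditions "length $\ge\delta\kappa^t$" define a nonempty compact convex set preserved by pullback. Brouwer's theorem gives a realization $Q^m$, with $|A_j|\asymp1$ and $|B_j|\le1$.

Pass to a limit $Q^m\to Q$. By Lemma 5, $Q$ is an infinite cascade with bounded geometry. Its pieces and critical points are ordered like those of $F$.

**Step 4: transfer to $F$.** The order-preserving conjugacy between these two Cantor sets of bounded geometry extends to a real-symmetric quasiconformal map. Take a large disc $V'$ as polynomial-like range for $Q$. Adjust the extension to map $V'$ to $V$ and to respect the dynamics on the boundaries.

Lift repeatedly through the sheets, always taking the lift that is increasing on the real line. The lifts keep the same dilatation bound and the same values on the Cantor sets. They converge to a quasiconformal conjugacy $h$ from $Q$ to $F$. This is the pullback argument [MS, Chapter VI].

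Let $\mu$ be the dilatation of $h$. Define a $Q^m$-invariant Beltrami coefficient $\mu_m$ as follows: use $\mu$ on the fundamental annulus in $V'$, pull it back, and put zero on the filled Julia set. Integrate $\mu_m$ by real-symmetric maps $h_m$ onto the sheets $U_j$, increasing on the real line and agreeing with $h$ at 0. Then $F^m=h_mQ^mh_m^{-1}$ is holomorphic, with the required critical points and periodic orbit.

Let $h_\infty$ be a limit of the $h_m$. Since $\mu_m\to\mu$ in measure on the escaping set of $Q$, the map $h_\infty h^{-1}$ is conformal off the Julia set. It conjugates $F$ to a holomorphic map, so its dilatation is invariant. By Step 2 it is conformal, and by normalization it is the identity.

Thus $F^m\to F$ on a complex neighbourhood of the pieces of our fixed level, and the periodic orbits converge to $K'$. Cut off $F^m-F$ outside thin neighbourhoods of those pieces. ∎

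**Corollary 8.** *For $\tau\in\{2,3\}$ there are $w\in W$, with $\|w\|_*$ arbitrarily small, such that $f+w$ is a cascade of type $\tau$.*

*Proof.* Let $H_{k,i}\circ\pi_{k,i}\to H_i(x^{\ell_i})$ be the rescaled transition maps of $f$. Put $w_i^m=H_i^{-1}\circ F_i^m-x^{\ell_i}$. These compactly supported functions tend to zero in $C^\infty$, and their derivatives vanish to order $\ell_i-1$ at 0.

For fixed $m$ we have $H_{k,i}\circ(\pi_{k,i}+w_i^m)\to F_i^m$. Make this an equality on the finite critical orbit of $F^m$ by adding a correction to $w_i^m$. The correction can be locally constant near that orbit and tend to zero as $k\to\infty$.

Now put $w(x)=a_i|J_i|^{\ell_i}w_i^m((x-c_i)/|J_i|)$ near $J_i$, and $w=0$ elsewhere. The derivative terms of $\|\cdot\|_*$ are invariant under this scaling, so $\|w\|_*$ is small. The new periodic orbit stays in disjoint thin neighbourhoods of the pieces of $f$ at the rescaling level. It therefore forms a cascade. ∎

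## 6. Uniform transversality

Let $(g,P)$ be a finite cascade with $\|g-f\|_*\le\varepsilon$. A *weight* is a function $\sigma:P\to\mathbb R$ such that $\sigma(x)=g'(x)\sigma(gx)$ at every noncritical $x\in P$. Put
$$\sigma(\beta)=\sum_{x\in P}\sigma(x)\beta(x),\qquad \Lambda(w)=\sum_{x\in P}\sigma(gx)\,w(x).$$
Write $\sigma_I$ for the first sum restricted to $I$. Then
$$\Lambda(\beta\circ g)=\sigma(\beta),\qquad \Lambda(g'\beta)=\sigma(\beta)\ \text{ if $\beta$ vanishes at the critical points.} \tag{5}$$

### 6.1 Three estimates

For a piece $I$, define
$$u(I)=|I|\sum_{I'\text{ child of }I}\ \sup\big\{|\sigma_{I'}(\beta)|:\ \beta\text{ complex affine},\ |\beta|\le1\text{ on }I'\big\}.$$
Let $u_n$ be the maximum of $u(I)$ over level $n$, with $u_n=0$ beyond the last level. Put $u_n^*=\sum_j\theta^{|j-n|}u_j$.

Let $\beta_I$ be the affine interpolant of $\beta$ at the endpoints of $I$, and put
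$$e(\beta,I)=\max_{P\cap I}|\beta-\beta_I|/|I|\le\operatorname{osc}_I\beta'.$$
Telescoping the interpolants from the children of $I$ down to single points gives
$$|\sigma_I(\beta)|\le u(I)\frac{\max_{P\cap I}|\beta|}{|I|}+\sum_{\text{pieces }I'\subsetneq I}u(I')\,e(\beta,I'). \tag{6}$$

Next we have
$$|\Lambda(w)|\le C\|w\|_*\sum_nu_n. \tag{7}$$
To see this, subtract the constant $w(c)$ on each critical component of $N$, at a cost of $Cu_0\|w\|_*$. The remainder is $g'\beta$, where $\beta(c)=0$ and $|\beta'|+d|\beta''|\le C\|w\|_*$. Thus $e(\beta,I)\le C\lambda_I\|w\|_*$, and (2), (5) and (6) apply. This proof uses only two derivatives of $w$.

Finally consider the quadratic differential $q(z)\,dz^2$, where
$$q(z)=\sum_{x\in P}\frac{\sigma(x)}{z-x}.$$
If $J$ has level $n$, $\operatorname{dist}(z,J)\le A|J|$ and $\operatorname{dist}(z,P)\ge|J|/A$, then
$$|q(z)|\le C_A\,u_n^*\,|J|^{-2}. \tag{8}$$
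Indeed, let $\beta(x)=1/(z-x)$ and $D=\operatorname{dist}(z,P\cap I)$. Then $e(\beta,I)\le\min\{2/(|I|D),\ |I|/D^3\}$. The ancestor $J^j$ of $J$ at level $j$ contributes $O(u_j\theta^{n-j}|J|^{-2})$ to (6). Group the other pieces of level $j$ by their last common ancestor $J^s$ with $J$, taking $s=0$ if there is none. For these pieces $D\gtrsim|J^s|$, so they contribute at most
$$Cu_j\sum_{s\le\min(j,n)}\theta^{j-s}|J^s|^{-2}\le Cu_j\theta^{|j-n|}|J|^{-2}.$$

### 6.2 Exponential decay

**Proposition 9.** *There are $\varepsilon,\gamma>0$, $n_0$ and $C$ such that every weight on every finite cascade with $\|g-f\|_*\le\varepsilon$ satisfies*
$$u_n\le Ce^{-\gamma n}\max_{j\le n_0}u_j.$$

*Proof.* Put $\alpha_n=\sqrt{\eta_n+\varepsilon}$. It suffices to find $\varepsilon$ and $n_0$ such that $u_n\exp(\alpha_0+\dots+\alpha_{n-1})$ always attains its maximum at some $n\le n_0$.

If this fails, we get a sequence of cascades and weights with $\varepsilon_k\to0$ and maximizing levels $n_k\to\infty$. Normalize so that $u_{n_k}=1$. Then
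$$u_n\le A\rho_k^{|n-n_k|}\ \text{ with }\rho_k\to1,\qquad \sum_{n\ge n_k}(\eta_n+\varepsilon_k)u_n\to0. \tag{9}$$
For the first assertion, take $A=1$ and let $\log\rho_k$ be the average of the decreasing sequence $\alpha_0,\dots,\alpha_{n_k-1}$. For the second, the sum is at most
$$\sum_{n\ge n_k}\alpha_n^2\exp\Big(-\sum_{n_k\le j<n}\alpha_j\Big)\le C\alpha_{n_k}.$$

Call a sequence *slow* if $\varepsilon_k\to0$, $n_k\to\infty$ and (9) holds for some $A$. We show that every slow sequence has $u_{n_k}\to0$, which gives the contradiction.

We first define the cancellation at level $n$. Let $c$ be a critical point of order $\ell$, and let $J\ni c$ be its piece of level $n$. Let $B$ be the disc with centre $|J|e^{i\pi/2\ell}$ and radius $\delta|J|$. Choose $\delta$ so small that these discs, for all levels, and their rotations by $\ell$-th roots of unity are disjoint and avoid $\mathbb R$. Put
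$$\Delta_n=\sum_c\iint_B\Big(\sum_{\zeta^\ell=1}|q(c+\zeta z)|-\Big|\sum_{\zeta^\ell=1}\zeta^2q(c+\zeta z)\Big|\Big)\ \ge0.$$
Beyond the last level put $\Delta_n=0$.

Given a slow sequence, pass to a subsequence along which $u_{n_k+s}$, $u^*_{n_k+s}$ and $\Delta_{n_k+s}$ converge for every $s\in\mathbb Z$. Denote the limits by $\bar u_s$, $\bar u_s^*$ and $\bar\Delta_s$. Then $\bar u_s\le A$ and $\bar u_s^*=\sum_t\theta^{|t-s|}\bar u_t$.

Fix $s$ such that the levels $n_k+s$ exist. For any other $s$, Claims 2 and 3 below are trivial. Take the limit maps $F_i:J_i\to J_{i+1}$ of Lemma 6. In the coordinate of $J_i$, the whole set $P$ converges to a closed nowhere dense set $K_i\subset\mathbb R$. By (8), the differentials converge to holomorphic differentials $q_i\,dz^2$ on $\mathbb C\setminus K_i$. Write
$$\langle q_i,\beta\rangle=\frac1{2\pi i}\oint q_i\,\beta\,dz,$$
where the contour closely surrounds $J_i$. This is the limit of the rescaled sums $\sigma_{J_i}(\beta)$.

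**Claim 1.** *If $\beta$ is a polynomial vanishing at $F_i(0)$, then $\langle q_{i+1},\beta\rangle=\langle q_i,(\beta\circ F_i)/F_i'\rangle$.*

Before passing to the limit, adjust the constant term of $\beta$ so that it vanishes at the critical value. The identity then holds exactly, by the definition of a weight. The test function on the right is
$$\beta_k=(B_k\circ\pi_k)/\pi_k',$$
where $B_k(0)=0$ and $B_k$ is bounded in $C^2$. It converges uniformly to $\beta_\infty=(\beta\circ F_i)/F_i'$.

Put $\xi=\eta(d)+\varepsilon_k$. In the rescaled coordinate, (3) gives
$$\beta_k'=B_k'(0)/\ell_i+O(|x|+\xi),\qquad \beta_k''=O(1+\xi/|x|).$$
Hence the sum of $e(\beta_k-\beta_\infty,I)$ over the pieces of level $n$ in $J_i$ is $O(\theta^{n-n_k-s}+\eta_n+\varepsilon_k)$.

Apply (6) to $\beta_k-\beta_\infty$. Any fixed number of levels contributes $o(1)$, by uniform convergence. The tail is small by (9). This proves the claim.

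**Claim 2.** *If $\bar\Delta_s=0$, then $\bar u_s=0$.*

Let $\zeta=e^{2\pi i/\ell_i}$. Equality holds in the triangle inequality on a disc. So either $q_i=0$, or $q_i(\zeta z)/q_i(z)$ is a nonzero constant.

We have $K_i\cap\zeta^{-1}K_i=\{0\}$. For $\ell_i\ge3$ this is obvious. For $\ell_i=2$ it follows from Lemma 5, because distinct pieces have images separated by definite gaps. Therefore $q_i$ extends holomorphically to $\mathbb C\setminus\{0\}$.

By (8), $z^2q_i$ is uniformly bounded on curves surrounding the critical pieces of all levels. If there is a last level, $q_i$ has at most a simple pole at 0. In either case $q_i=\kappa_i/z^2$ for a constant $\kappa_i$. Claim 1 with $\beta(z)=z-F_i(0)$ gives $\kappa_{i+1}=\kappa_i/\ell_i$. Going around the cycle shows that every $q_i$ is zero.

So the rescaled functionals $\sigma_{J_i}$ tend to zero on polynomials. By (6) and (9), for each $L$ and all large $k$ they are bounded by $C_L\|\beta\|_{C^0}+C\theta^{L/2}\|\beta\|_{C^2}$. They therefore tend to zero uniformly on bounded subsets of $C^2$.

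The test functions defining $u(I)$ extend to $I$ with bounded rescaled $C^2$ norm, by Lemma 5. By Lemma 6 they remain bounded when transported to the next critical piece. Hence $\bar u_s=0$.

**Claim 3.** *For uniform constants $L$ and $C$,*
$$\sum_{t\ge s+L}\bar\Delta_t\le C\Big(\bar u_s^*+\liminf_{t\to\infty}\bar u_t^*\Big).$$

Take a thin complex neighbourhood, of definite width, of $\{x^{\ell_i}:x\in J_i\}$. Let $\Omega_i$ be its full preimage under $z^{\ell_i}$, and let $\Omega'_{i+1}$ be its image under $H_i$. Both $\Omega_i$ and $\Omega_i'$ contain a definite neighbourhood of $J_i$ and stay a definite distance from $K_i\setminus J_i$. Write $F:\Omega\to\Omega'$ and $q$ for the disjoint unions over $i$, and put
$$F_*q(y)=\sum_{F(z)=y}\frac{q(z)}{F'(z)^2}.$$

By Claim 1, all moments of $(y-F_i(0))(q-F_*q)$ along $\partial\Omega'_{i+1}$ vanish. So this function extends holomorphically to $\Omega'_{i+1}$. The maximum principle and (8) give
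$$\iint_{\Omega'}|q-F_*q|\le C\bar u_s^*.$$

If there are infinitely many levels, $q$ need not be integrable, so we remove a deep cycle. Take a piece $I$ of relative level $t$, of period $p$ under $F$. Let $E_0$ be its complex $\delta'|I|$-neighbourhood, with $\delta'$ small and fixed. Put
$$E_j=F^j(E_0),\qquad E'=\bigcup_{j<p}E_j,\qquad E=F(E').$$
Near each piece $I'$ we have $|F'|\le(1+C\lambda_{I'})|F(I')|/|I'|$. By (2), each $E_j$ therefore lies in the $C\delta'$-scaled neighbourhood of its piece. Since $E\setminus E'\subset E_p\setminus E_0$, estimate (8) gives
$$\iint_{E\setminus E'}|q|\le C\bar u_t^*. \tag{10}$$
If there is a last level, take $E=E'=\varnothing$.

Choose $L$ so that the discs defining $\bar\Delta_j$ lie in $\Omega$ for $j\ge s+L$. Fix finitely many such $j$. For large $t$ the images of their discs avoid $E$. The triangle inequality then gives
$$\iint_{\Omega'\setminus E}|F_*q|\le\iint_{\Omega\setminus E'}|q|-\sum_j\bar\Delta_j.$$
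Consequently
$$\sum_j\bar\Delta_j\le\iint_{\Omega\setminus\Omega'}|q|+\iint_{E\setminus E'}|q|+\iint_{\Omega'}|q-F_*q|\le C(\bar u_s^*+\bar u_t^*).$$
This proves the claim.

**Conclusion.** Claim 3 gives $\sum_{t\in\mathbb Z}\bar\Delta_t<\infty$. It follows that $\bar u_t\to0$ as $|t|\to\infty$. Otherwise, shift the base levels along a sequence $|t_j|\to\infty$ and take $k$ sufficiently large for each $j$. This produces a slow sequence with $\bar\Delta_0=0$ and $\bar u_0>0$, contrary to Claim 2.

Thus $\bar u_t^*\to0$ at both ends. Claim 3 now shows that every $\bar\Delta_t$ vanishes, and Claim 2 gives $\bar u_0=0$. ∎

### 6.3 Transversal families

Now allow finitely many solenoids without flat critical points. Let $N$ be the union of disjoint neighbourhoods of them. From now on, a cascade on $N$ means a cascade near each solenoid.

Consider a $C^1$ finite-dimensional family $f_t\in f+W$ with $f_0=f$, and let $\mathcal V\subset W$ be its tangent space at 0. Call the family *transversal* if there are $\varepsilon$ and $C$ such that
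$$\|\Lambda\|\le C\,\|\Lambda|_{\mathcal V}\| \tag{11}$$
for all weights on all finite cascades with $\|g-f\|_*\le\varepsilon$. The norms are dual to $\|\cdot\|_*$.

If $f$ is a polynomial of degree $\nu$, define its *polynomial family* as follows. Write $f'=T\prod(x-c)^{\ell_c-1}$, with the product over the critical points in $N$. Vary the points $c$, the coefficients of $T$ and the constant term of $f$. Then conjugate by a translation on each critical component of $N$, to put the critical points back in place.

The tangent vectors of this family are
$$v+f'\alpha-\alpha\circ f.$$
Here $v$ is any polynomial of degree at most $\nu$ whose derivative vanishes to order $\ell_c-2$ at each $c$. The function $\alpha$ is locally constant, vanishes on noncritical components, and is determined by the condition $v+f'\alpha\in W$.

**Proposition 10.**

*(a) Let $\Pi$ be a polynomial without zeros on $N$. There is a finite-dimensional space $\mathcal V\subset W$ of polynomials divisible by $\Pi$ such that $f+\mathcal V$ is transversal.*

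*(b) If $f$ is a polynomial, its polynomial family is transversal.*

*Proof.* Suppose not. In (a), use an increasing exhaustion of the space of all polynomials in $W$ divisible by $\Pi$. We obtain $g_k\to f$ and weights $\sigma_k$, normalized by $\max_{n\le n_0}u_n=1$, such that $\Lambda_k$ tends to zero on every allowed direction.

By Proposition 9, (6) and (7), the $\Lambda_k$ are bounded on $W$ and the $\sigma_k$ are bounded on $C^2$. Let $\sigma$ be a weak limit of the $\sigma_k$. It is nonzero, because the normalization involves only a compact family of $C^2$ test functions.

(a) For any polynomial $\beta$, (5) gives $\sigma(\beta)=\lim\Lambda_k(\beta\circ f)$. By the Weierstrass theorem with finitely many linear constraints, $\beta\circ f$ is a $C^R(N)$ limit of allowed directions. So $\sigma(\beta)=0$. Thus $\sigma=0$, a contradiction.

(b) Let $z$ be a nonreal regular value of $f$. Put
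$$\beta_z(x)=\frac1{z-x},\qquad \gamma_z(x)=\sum_{f(y)=z}\frac1{f'(y)^2(y-x)},\qquad v=\beta_z\circ f-f'\gamma_z.$$
The poles cancel, so $v$ is a polynomial of degree at most $\nu-2$. Let $\alpha=\gamma_z(c)$ on the component containing $c$. Then
$$v+f'\alpha-\alpha\circ f=\beta_z\circ f-f'(\gamma_z-\alpha)-\alpha\circ f$$
is a complexified tangent vector.

Apply $\Lambda_k$ to this vector. By (7), which needs only two derivatives, replacing $f$ by $g_k$ on the right costs $o(1)$. So (5) gives $\sigma(\beta_z)=\sigma(\gamma_z)$. In other words, $q(z)=\sigma(\beta_z)$ satisfies $q=f_*q$.

Take a large disc $\Omega'$ and put $\Omega=f^{-1}(\Omega')\Subset\Omega'$. Construct $E'$ and $E$ as in Claim 3, around a deep cycle of each solenoid. Then $\iint_{\Omega'\setminus E}|q|\le\iint_{\Omega\setminus E'}|q|$, and hence
$$\iint_{\Omega'\setminus\Omega}|q|\le\iint_{E\setminus E'}|q|.$$
The right side tends to zero with the depth, by (10) and Proposition 9. So $q=0$, and $\sigma$ annihilates all polynomials. This is again a contradiction. ∎

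## 7. Proofs of the theorems

**Proposition 11 (closing lemma).** *In a transversal family, for each $\tau\in\{2,3\}$, there are arbitrarily small $t$ for which $f_t$ is a cascade of type $\tau$.*

*Proof.* Take $w$ from Corollary 8, applied near each solenoid, and put
$$g_{s,t}=f_t+(1-s)w.$$
For $g_{0,0}$, each critical point $c_i$ reaches the next critical point $c_i^+$ on its orbit after some number $p_i$ of steps. Put
$$\Phi_i(s,t)=g_{s,t}^{p_i}(c_i)-c_i^+.$$

Suppose $g=g_{s,t}$ is a cascade with the same combinatorics as $g_{0,0}$. For a real vector $(y_i)$, define
$$\sigma(g^jc_i)=y_i\,Dg^{p_i-j}(g^jc_i),\qquad 1\le j\le p_i.$$
This is a weight. By the chain rule, its functional $\Lambda$ is the derivative of $\sum y_i\Phi_i$ with respect to the map. It is nonzero when $y\ne0$.

For small $t$ and $w$, (11) gives $\|\Lambda\|\le C|y\cdot\partial_t\Phi|$. Hence $\partial_t\Phi$ is onto, and
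$$|y\cdot\partial_s\Phi|\le C\|w\|_*\,|y\cdot\partial_t\Phi|\qquad\text{for all }y.$$
So the least-norm solution of $\partial_t\Phi\,\dot t=-\partial_s\Phi$ is continuous in $(s,t)$ and satisfies $|\dot t|\le C\|w\|_*$. The constant does not depend on the periods.

Integrate this equation from $t(0)=0$. The relations $\Phi=0$ persist. By Lemma 5, points of the periodic orbits cannot collide, so the combinatorics persists as well. The solution therefore extends to $s=1$. Then $f_{t(1)}$ is the required cascade, and $|t(1)|\le C\|w\|_*$. ∎

**Lemma 12.** *Let a zero entropy map $f$ have finitely many solenoids, and let $g_k\to f$ in $C^1$. Suppose each solenoid meets a fixed open interval in which, for each large $k$, the periods of $g_k$ are bounded. Then $g_k$ has finite type for large $k$.*

*Proof.* Otherwise (S2) gives simple orbits that avoid these intervals and have periods tending to infinity. This contradicts Lemma 1. ∎

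A cascade of type 3 is chaotic, because its period is divisible by 3.

A cascade of type 2 has bounded periods in the union of its level 0 pieces. To see this, take a periodic orbit there, and let $n$ be the last level whose pieces contain it. Either $n$ is the last level of the cascade, or the orbit lies in the gaps of level $n$, one in each piece. In both cases the map is monotone on the intervals concerned, so the period is at most $2^{n+1}p_0$. Since the level 0 pieces converge to those of $f$, such cascades supply the intervals needed in Lemma 12.

**Proof of Theorem C.** By Lemmas 1 and 4, $f$ has at least one solenoid, and each solenoid contains a critical point. So there are finitely many. Apply Propositions 10(b) and 11 to all of them, and undo the translations. Type 3 gives chaotic polynomials. Type 2 gives polynomials of finite type, by Lemma 12. ∎

**Keeping the interval invariant.** For Theorems A and B, the perturbations must be self-maps. Put $I'=[0,1]\cup N$. Then $f(I')\subset I'$ and $f(N)\subset\operatorname{int}I'$. By Lemma 4, passing to $I'$ adds no periodic orbits or solenoids. Since $N$ may be arbitrarily thin, the affine rescaling of $f|I'$ to $[0,1]$ is arbitrarily close to $f$. So it suffices to perturb on $I'$.

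In the smooth case, multiply the polynomials of Proposition 10(a) by a fixed cutoff function, equal to 1 on $N$ and supported close to $N$.

In the analytic case, only finitely many points of $I'$ map to $\partial I'$, and none of them lies in $N$. Choose $\Pi$ to vanish at these points to such high order that $|\Pi|\le C\operatorname{dist}(f,\partial I')$ on $I'$.

In both cases, small members of the family preserve $I'$. The family is finite-dimensional, so $t\to0$ implies convergence in $C^r$.

**Proof of Theorem A.** Choose a solenoid, using Lemma 1. If it contains a flat critical point, apply Proposition 2. Otherwise apply Propositions 10(a) and 11 with $\tau=3$. The remaining assertions follow because the finite type and chaotic classes are open. ∎

**Proof of Theorem B.** Regular critical points are isolated, so the closure of the union of the solenoids contains finitely many critical points. By Lemma 4 there are finitely many solenoids. Near those without flat critical points, apply Propositions 10(a) and 11 with $\tau=2$.

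Suppose a remaining solenoid contains a flat regular critical point $c$. Let $J\ni c$ be a deep piece. By Lemma 5, a definite scaled neighbourhood of $J$ meets no other piece of its level. Take a rescaled bump function $\chi$ supported there, equal to 1 on $J$ and monotone on each side. Replace $f$ by
$$f(c)+(1-\chi)(f-f(c)).$$
By flatness, this change tends to zero in $C^r$ with the depth of $J$.

Down to the level of $J$, the new map sends pieces into pieces and is weakly monotone on gaps. It is constant on $J$. The argument given for type 2 cascades therefore bounds its periods in the level 0 pieces. Lemma 12 completes the proof. ∎
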